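\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\dx}{\,\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\ar}{\mathfrak a}
\newcommand{\ngl}{\mathfrak o}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\title{Motion by curvature of hard shocks in asymmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

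\begin{document}
\maketitle

\begin{abstract}
We study the exclusion process with an arbitrary irreducible finite range jump law with nonzero drift, in any dimension $d\ge2$, in a cylinder of width $N$ which is full far downstream and empty far upstream. We determine its behavior at times of order $N^2$. Whatever the initial arrangement of particles in a slab of thickness $O(N)$, a hard shock forms: the density jumps from one to zero across the graph of a function $h$. The shock then follows the curvature flow $\partial_th\in\dv\Phi(\nabla h)$, where $\Phi$ is a maximal monotone map which depends only on the jump law. Already for nearest neighbor jumps $\Phi$ can be multivalued, as in crystalline flows. The proof uses no information on the stationary states of the shock, whose existence is not known in general.
\end{abstract}

\section{Introduction}
We work with the exclusion process in dimension $d\ge2$. Each site holds at most one particle, and a particle at $x$ jumps to $x+z$ at rate $p(z)$ if that site is vacant. Throughout, $p$ is a probability on $\Z^d\setminus\{0\}$ whose support $S$ is finite and generates the group $\Z^d$, and the drift $m=\sum_zzp(z)$ is nonzero. We label the axes so that $m_d<0$ and think of the last coordinate as height. Put $n=d-1$. The particles move in the cylinder $\cC_N=(\Z/N\Z)^n\times\Z$, and $\eta_t$ is the configuration at time $t$.

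At times of order $N$, the density of the exclusion process is the entropy solution of
\begin{equation}\label{burgers}
\partial_t\rho+m\cdot\nabla\big(\rho(1-\rho)\big)=0,
\end{equation}
see \cite{Rez91}. If $\rho=1$ far below and $\rho=0$ far above, then on each line parallel to $m$ the mass settles until $\rho$ jumps from one to zero. Following Nejjar \cite{Nej21}, we call such a jump a \emph{hard shock}.

In one dimension much is known about hard shocks. They are described microscopically by blocking measures, which are explicit for nearest neighbor jumps \cite{Lig76} and exist for all finite range jump laws with a drift \cite{BM02}. In \cite{Nej21}, relaxation to the blocking measure is the key to a product of Tracy--Widom laws for a particle entering the shock.

For $d\ge2$ a hard shock is a hypersurface. Every graph in the direction $m$ is a stationary solution of \eqref{burgers}, so this equation cannot tell what happens next. On the other hand, particles keep sliding along the shock, and one expects them to change its shape at times of order $N^2$. The usual route to such a result goes through the stationary states of a planar shock of each slope. But apart from special slopes for special $p$, where they are product measures \cite{BL05}, these states are not known to exist. In this paper we derive the law of motion of the shock without them, for every $p$ and $d\geq 2$.

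To state the results, write $x=(x',x_d)$ and let
\[
\hat x=x'-\frac{x_d}{m_d}\,m'\in\R^n
\]
be the projection of $x$ along the drift. Thus $\hat m=0$, and $x\mapsto(\hat x,x_d)$ preserves volume. Let $\T^n=\R^n/\Z^n$. The empirical density $\rho^N_t$ is the function on $\T^n\times\R$ which equals $\eta_{N^2t}(x)$ on the image of the cube $x+[0,1)^d$ under $x\mapsto(\hat x,x_d)/N$. For $f:\T^n\to\R$ we put $\1_f(y,y_d)=\1\{y_d\le f(y)\}$.

A set-valued map $\Phi$ on $\R^n$ is \emph{monotone} if $(\xi-\xi')\cdot(a-a')\ge0$ whenever $a\in\Phi(\xi)$ and $a'\in\Phi(\xi')$. It is \emph{maximal monotone} if moreover it has no proper monotone extension. A \emph{solution} of
\begin{equation}\label{pde}
\partial_th\in\dv\Phi(\nabla h),\qquad h(0,\cdot)=h_0,
\end{equation}
is a function $h$ which, for every $T$, lies in $C([0,T];L^2(\T^n))\cap L^2(0,T;H^1(\T^n))$, starts from $h_0$, and satisfies $\partial_th=\dv a$ for some square integrable field $a$ with $a\in\Phi(\nabla h)$ a.e. For monotone $\Phi$, the $L^2$ distance between two solutions is nonincreasing, so there is at most one solution. Our main result is the following.

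\begin{thm}\label{main}
There are a maximal monotone map $\Phi$ on $\R^n$ with nonempty values and constants $c,C>0$, all depending only on $p$, such that
\begin{equation}\label{growth}
|a|\le C(1+|\xi|),\qquad \xi\cdot a\ge c|\xi|^2-C\qquad\text{for all }a\in\Phi(\xi),
\end{equation}
and such that the following holds. Consider deterministic initial configurations on $\cC_N$ which, for some fixed $K$, are full below height $-KN$ and empty above height $KN$. Assume that for some bounded $h_0$ and all $\psi\in C(\T^n)$,
\begin{equation}\label{init}
\lim_{N\to\infty}\iint\psi(y)\big(\rho^N_0(y,y_d)-\1\{y_d\le0\}\big)\dx y\dx y_d=\int\psi h_0 .
\end{equation}
Then \eqref{pde} has a unique solution $h$, and for every $t>0$,
\[
\lim_{N\to\infty}\E\,\big\|\rho^N_t-\1_{h(t,\cdot)}\big\|_{L^1(\T^n\times\R)}=0 .
\]
\end{thm}

A few comments may help. Condition \eqref{init} only prescribes the mass in each macroscopic tube parallel to the drift, and it always holds along a subsequence. No shock and no local equilibrium are assumed at time $0$. Where $\Phi$ is smooth, \eqref{pde} says that the velocity of the shock is a linear function of its curvatures, with nonnegative coefficients depending on its orientation. The vector $-\Phi(\xi)$ is the current along a planar shock of slope $\xi$, see \eqref{PhiN}.

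Our second result concerns the sharpness of the shock. Define the perimeter
\[
\cP(\eta)=\sum_{x,z}p(z)|\eta(x)-\eta(x+z)|.
\]

\begin{thm}\label{sharp}
Let $h_0$ be Lipschitz and $\eta_0(x)=\1\{x_d\le Nh_0(\hat x/N)\}$. Then $h$ is continuous, and:
\begin{enumerate}
\item[(a)] For all large $N$ and all $t\ge0$, $\ \E\int_0^t\cP(\eta_s)\dx s\le CN^{d-1}(t+1)$, with $C=C(p,h_0)$.
\item[(b)] For all $T,\eps,k>0$, with probability $1-O(N^{-k})$ the following holds for all $t\le T$ and $x\in\cC_N$: the site $x$ is empty at time $N^2t$ if $x_d/N>h(t,\hat x/N)+\eps$, and it is occupied if $x_d/N<h(t,\hat x/N)-\eps$.
\end{enumerate}
\end{thm}

Thus, on average, there is only a bounded number of particle--hole bonds per unit area of the shock. Finally, the generality of maximal monotone maps cannot be avoided.

\begin{thm}\label{facets}
\begin{enumerate}
\item[(a)] Let $p$ be nearest neighbor, with $0<p(e_d)<p(-e_d)$ and $m'\ne0$. Then $\Phi(0)$ contains a segment of positive length.
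\item[(b)] For any $p$, we have $\Phi(\xi)=\{0\}$ on the open set of all $\xi$ such that $z_d<\xi\cdot\hat z$ for every $z\in S$.
\end{enumerate}
\end{thm}

A jump of $\Phi$ as in (a) is the characteristic feature of crystalline curvature flows. We have no formula for $\Phi$ and do not decide where it is strictly monotone. We also obtain no limit law for the fluctuations of the shock.

\subsection{Comparison with other interface dynamics}
The closest earlier results on exclusion are the following. Bramson and Liggett \cite{BL05} characterized the stationary product measures on $\Z^d$ and began the study of the non-product ones. Caputo and Martinelli \cite{CM02} showed that a reversible nearest neighbor version of our model has a spectral gap of order $N^{-2}$. Landim, Sued and Valle \cite{LSV04} proved a diffusive limit for asymmetric exclusion in $d\ge3$, for profiles which are constant along the drift and hence contain no shock of the present kind.

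Motion by curvature is predicted for a wide class of lattice dynamics \cite{Spo93}. It has been derived, for instance, for long range interactions \cite{KS95}, for the $\nabla\phi$ model \cite{FS97}, for the planar Ising model at zero temperature \cite{LST14} and for a dynamics of lozenge tilings \cite{LT18}. In those works either the interaction is rescaled, or the interface is described by a height function with well understood Gibbs measures. Here the rates are fixed, the dynamics is in general irreversible, and the interface has overhangs. To our knowledge Theorem \ref{main} is new for every $d\ge2$, even for nearest neighbor jumps.

\subsection{Graphical construction and applications}\label{prelim}
\paragraph{Tilted cylinders.} For $\xi\in\R^n$, choose $\mathbf b_1,\dots,\mathbf b_n\in\Z^d$ with $(\mathbf b_i)_d=\lfloor N\xi_i\rfloor$ and $\hat{\mathbf b}_i\in Ne_i+[0,1)^n$. Let $\Gamma$ be the group they generate and $\cC_N(\xi)=\Z^d/\Gamma$, so that $\cC_N(0)=\cC_N$. For large $N$ there is a unique $w=w_N(\xi)$ with $\mathbf b_d=w\cdot\hat{\mathbf b}$ for all $\mathbf b\in\Gamma$, and $w=\xi+O(1/N)$. The area of the cross section is $\ar=|\det(\hat{\mathbf b}_1,\dots,\hat{\mathbf b}_n)|=N^n(1+O(1/N))$. Sections \ref{secper} and \ref{secpos} deal with any of these cylinders.

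\paragraph{Conventions.} The number $K\ge1$ bounds $|\xi|$ and the other parameters as indicated. The constants $c,C$ depend on $p$ and $K$, while $C_0$ depends only on $p$. The size $N$ is large in terms of $p$ and $K$. A quantity is \emph{negligible}, and denoted by $\ngl$, if it is $O(N^{-k})$ for each $k$, uniformly in the remaining parameters. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We set
\[
L=\log^2N,\qquad\gamma=\frac1{10d},\qquad u_t(x)=\E\eta_t(x),\qquad \chi_{x,y}(\eta)=\eta(x)(1-\eta(y)).
\]

\paragraph{The basic coupling.} Attach to each pair $(x,z)$ an independent Poisson clock of rate $p(z)$. When it rings, arrange the values at $x$ and $x+z$ so that the larger one is at $x+z$. This constructs all exclusion processes on the cylinder together. The coupling preserves order and does not increase the $\ell^1$ distance \cite[Chapter VIII]{Lig85}. The same rule defines a dynamics for real valued configurations $\theta$. It commutes with the addition of constants, and each level set $\1\{\theta_t>k\}$ is an exclusion process.

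\paragraph{Gauges.} Call $F:\R^n\to\R$ \emph{compatible} if $F(y+\hat{\mathbf b})=F(y)+\mathbf b_d$ for all $y$ and $\mathbf b\in\Gamma$. A \emph{gauge} is a function $\zeta(x)=x_d-F(\hat x)$ on the cylinder, where $F$ is compatible and $C^2$, $|\nabla F|\le K$, and $\|D^2F\|\le|m_d|/\sum_zp(z)|\hat z|^2$. It is \emph{affine} if $F$ is. Writing $\nabla_z\zeta(x)=\zeta(x+z)-\zeta(x)$ and using $\hat m=0$, we have
\begin{equation}\label{gauge}
\sum_zp(z)\nabla_z\zeta(x)\le\frac{m_d}2<0,\qquad\#\{x:a\le\zeta(x)\le a+1\}\le CN^n .
\end{equation}
The map $\eta\mapsto1-\eta(-\,\cdot)$ preserves the dynamics, and $-\zeta(-\,\cdot)$ is again a gauge. Hence every statement about particles above the shock has a counterpart for holes below it.

Let $\Omega$ be the countable set of configurations which differ from $\1\{\zeta\le0\}$ at finitely many sites. It does not depend on $\zeta$. For $\eta\in\Omega$,
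\begin{equation}\label{telescope}
\sum_x\big(\eta(x)-\eta(x+z)\big)=(z_d-w\cdot\hat z)\,\ar .
\end{equation}
Indeed, the left side is independent of $\eta$ and additive in $z$, and for large multiples of $z$ it counts the sites of a thick slab. Consequently the total jump rate $\cA=\sum_{x,z}p(z)\chi_{x,x+z}$ satisfies
\begin{equation}\label{PA}
\cP=2\cA+|m_d|\ar .
\end{equation}
Since any $y\in\Z^d$ is a sum of $O(|y|)$ elements of $\pm S$, we also have
\begin{equation}\label{shift}
\sum_x|\eta(x)-\eta(x+y)|\le C_0|y|\cP(\eta).
\end{equation}

A process is \emph{standard} for $\zeta$ if $\eta_0$ is deterministic and equals $\1\{\zeta\le0\}$ outside $\{|\zeta|\le KN\}$. The generator $\mathcal L$ satisfies $\mathcal Lf\le Cf$ for $f=\sum_xe^{\zeta(x)}\eta(x)$. Together with the counterpart for holes, this shows that the process stays in $\Omega$ and does not explode. It also shows that a standard process obeys
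\begin{equation}\label{speed}
\sum_{\zeta(x)>a}u_t(x)+\sum_{\zeta(x)<-a}(1-u_t(x))\le e^{C(t+N)-a},\qquad a\ge0 .
\end{equation}

\subsection{Method of proof}
There are three steps. First we bound the perimeter. A hard shock produces a bounded amount of entropy per unit area and time. Where little entropy is produced, the law is almost invariant under local exchanges, and so every particle--hole bond contributes to a downward current. The potential energy can pay only for a limited amount of this current. We use the Feynman--Kac formula for the global version of this argument, as is customary in hydrodynamics, and the entropy of marginals, as in \cite{Fri90}, for its local version.

Second, the perimeter controls the variance of particle counts. This implies that the mean density is close to $0$ or $1$ at most sites. An iteration in the manner of De Giorgi then removes all stray particles at distance $N^{1-\gamma}$ from a planar shock.

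Third, we compare a given shock with a whole stack of planar shocks, namely the level sets of a real valued process $\theta$. Under the basic coupling, no move decreases $\sum_x\eta(x)\theta(x)$. From this we deduce that the currents along the two shocks are monotonically related to their slopes (Proposition \ref{compare}). This single inequality shows that the planar currents at different scales are consistent, which defines $\Phi$, and it identifies the current of a curved shock. It is an integrated form of the coupling inequality of \cite{Rez91}, and plays the role that $L^2$ contraction has in \cite{FS97,LT18}. The way we use it follows Minty's method for monotone operators \cite{Bre73} and the oscillating test functions of Murat and Tartar \cite{MT97}.

\subsection{Outline}
Section \ref{secper} contains the bounds on perimeter and entropy, and Section \ref{secpos} the bounds on particle positions. In Section \ref{secflux} we prove the comparison inequality and construct $\Phi$. Section \ref{seclip} treats Lipschitz initial shocks. The proofs of the three theorems are completed in Section \ref{secend}.

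\section{Bounds on the perimeter using entropy}\label{secper}
Let $\Lambda$ be a set of sites and $\Lambda^\circ=\{x\in\Lambda:x+S\subset\Lambda\}$. Let $\mu$ be a probability measure on a countable subset of $\{0,1\}^\Lambda$. With $\eta^{xy}$ denoting $\eta$ after the exchange of the values at $x$ and $y$, put $D_{x,y}=\sum_\eta(\sqrt{\mu(\eta^{xy})}-\sqrt{\mu(\eta)})^2$. For $x\in\Lambda^\circ$ let
\[
D_x=\sum_zp(z)D_{x,x+z},\qquad P_x=\sum_zp(z)\mu\big(\eta(x)\ne\eta(x+z)\big),\qquad\alpha_x=\sum_zp(z)\mu(\chi_{x,x+z}).
\]

\begin{lem}\label{static}
For $x\in\Lambda^\circ$ and $z\in S$,
\[
|\mu(\chi_{x,x+z})-\alpha_x|+|\mu(\eta(x+z)-\eta(x))|\le C_0\sqrt{D_xP_x}.
\]
In particular, by \eqref{gauge}, every gauge satisfies
\begin{equation}\label{down}
\sum_zp(z)\nabla_z\zeta(x)\,\mu(\chi_{x,x+z})\le\frac{m_d}2\alpha_x+C\sqrt{D_xP_x}.
\end{equation}
\end{lem}
\begin{proof}
If $0\le f\le1$, then by the Cauchy--Schwarz inequality
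\[
\Big|\sum_\eta\mu(\eta)\big(f(\eta^{yy'})-f(\eta)\big)\Big|\le\sum_{\eta(y)\ne\eta(y')}|\mu(\eta^{yy'})-\mu(\eta)|\le2\sqrt{D_{y,y'}\,\mu(\eta(y)\ne\eta(y'))}.
\]
Taking $f=\eta(x)$ and $(y,y')=(x,x+z)$ bounds the second term. For the first, take $f=\chi_{x,x+z}$ and $(y,y')=(x+z,x+z')$, which turns $f$ into $\chi_{x,x+z'}$, and average over $z'$ with weights $p(z')$. The exchange of $y$ and $y'$ is a product of three exchanges involving $x$, each an isometry of $\ell^2$. Hence $\sqrt{D_{y,y'}}\le2\sqrt{D_{x,y}}+\sqrt{D_{x,y'}}\le C_0\sqrt{D_x}$. Also $\mu(\eta(y)\ne\eta(y'))\le C_0P_x$.
\end{proof}

The potential energy associated with a gauge is
\[
W(\eta)=\sum_x\zeta(x)\big(\eta(x)-\1\{\zeta(x)\le0\}\big)=\sum_x|\zeta(x)|\,\big|\eta(x)-\1\{\zeta(x)\le0\}\big| .
\]

\begin{prop}\label{FK}
There are $\beta,c,C>0$ such that for all gauges, all $\eta_0\in\Omega$ and all $t\ge0$,
\[
\E\exp\Big(\beta W(\eta_t)+c\int_0^t\cP(\eta_s)\dx s\Big)\le\exp\big(2\beta W(\eta_0)+CN^n(t+1)\big).
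\]
In particular, for a standard process,
\begin{equation}\label{perim}
\int_0^{KN^2}\cP(\eta_s)\dx s\le CN^{d+1}\qquad\text{in expectation and w.o.p.}
\end{equation}
\end{prop}
\begin{proof}
Let $\mathcal L'=e^{-2\beta W}\mathcal Le^{2\beta W}$. Take a finitely supported $f\ge0$ on $\Omega$ with $\sum f^2=1$, and let $\mu=f^2$ and $u(x)=\mu(\eta(x))$. A jump from $x$ to $x+z$ changes $W$ by $\nabla_z\zeta(x)$, and
\[
\sum_\eta\chi_{x,y}(\eta)f(\eta)f(\eta^{xy})=\mu(\chi_{x,y})+\tfrac12(u(y)-u(x))-\tfrac14D_{x,y}.
\]
So, in $\ell^2(\Omega)$ with counting measure,
\[
\langle f,\mathcal L'f\rangle=\sum_{x,z}p(z)\Big[(e^{2\beta\nabla_z\zeta(x)}-1)\mu(\chi_{x,x+z})+e^{2\beta\nabla_z\zeta(x)}\Big(\frac{u(x+z)-u(x)}2-\frac{D_{x,x+z}}4\Big)\Big].
\]
Let $D=\sum_xD_x$. For small $\beta$, Lemma \ref{static} and \eqref{telescope} bound the right side by
\[
\tfrac12|m_d|\ar+(\beta m_d+C\beta^2)\mu(\cA)+C\beta\sqrt{D\,\mu(\cP)}-\tfrac18D .
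\]
The last two terms sum to at most $C\beta^2\mu(\cP)$. By \eqref{PA} we can therefore fix $\beta$ and $c$ such that $\langle f,(\mathcal L'+c\cP)f\rangle\le CN^n$. The off-diagonal entries of $\mathcal L'$ are nonnegative, so the same bound holds for $f$ of either sign.

The restriction of $\mathcal L'+c\cP$ to any finite subset of $\Omega$ thus generates a semigroup of norm at most $e^{CN^nt}$. Apply it to $e^{-\beta W}$, whose squared norm is at most $\prod_x(1+e^{-2\beta|\zeta(x)|})\le e^{CN^n}$, and evaluate at $\eta_0$. By the Feynman--Kac formula this gives the claim for the process killed on leaving the finite set. Now let the set increase to $\Omega$. Finally, $W(\eta_0)\le CN^{d+1}$ for a standard process, so \eqref{perim} follows from the inequalities of Jensen and Markov.
\end{proof}

Next we localize. Let $\Lambda$ be finite, let $\mu_t$ be the law of the restriction of $\eta_t$ to $\Lambda$, and let $\Ent_\Lambda(t)$ be its Shannon entropy. From now on $D_x,P_x,\alpha_x$ refer to $\mu_t$. Let $J_\Lambda(t)$ be the expected rate of jumps with exactly one endpoint in $\Lambda$.

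\begin{lem}\label{entropy}
For $\eta_0\in\Omega$ and $0\le s<t$,
\[
\int_s^t\Big[\frac12\sum_{x\in\Lambda^\circ}D_x+\sum_{x,x+z\in\Lambda}p(z)\big(u(x)-u(x+z)\big)\Big]\le\Ent_\Lambda(t)+L\int_s^tJ_\Lambda+|\Lambda|(t-s)e^{-L}.
\]
\end{lem}
\begin{proof}
The measure $\mu_t$ solves a forward equation whose rates $r(\eta,\eta')$ are the conditional expectations of the true rates given the configuration in $\Lambda$. Its support is constant for $t>0$, and there
\[
\frac{\mathrm d}{\mathrm dt}\Ent_\Lambda=\sum_{\eta,\eta'}r(\eta,\eta')\mu_t(\eta)\log\frac{\mu_t(\eta)}{\mu_t(\eta')}.
\]
For a jump inside $\Lambda$ we use $a\log(a/b)\ge(\sqrt a-\sqrt b)^2+a-b$. The jump from $x$ to $x+z$ then contributes at least $p(z)(\frac12D_{x,x+z}+u(x)-u(x+z))$. The other transitions flip a single site, at a rate at most $1$. For these we use $a\log(a/b)\ge-La-e^{-L}b$, so they contribute at least $-LJ_\Lambda-|\Lambda|e^{-L}$. Integrate and use $\Ent_\Lambda(s)\ge0$.
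\end{proof}

\section{Bounds on particle positions}\label{secpos}
We begin with two consequences of \eqref{perim}. Let $B_R=\{1,\dots,R\}^d$.

\begin{lem}\label{conc}
For a process which is standard for $\zeta$, and for $t\le KN^2$:
\begin{enumerate}
\item[(a)] $\sum_xu_t(x)(1-u_t(x))\le CN^{2/3}\,\E\cP(\eta_t)+CN^{d-1/3}$;
\item[(b)] w.o.p., $\sum_{\zeta(x)>0}(\eta_t(x)-u_t(x))\le N^{d-1/9}$.
\end{enumerate}
\end{lem}
\begin{proof}
The configurations before and after a jump both arise by adding one particle to the same configuration. Under the basic coupling, an added particle remains a single added particle. Hence, at each jump of $\eta_s$, the martingale $s\mapsto\E[\eta_t(\cdot)\mid\eta_s]$ changes by a difference of two probability vectors.

(a) Let $R=\lceil N^{2/3}\rceil$, and let $\eta^R(x)$ be the average of $\eta_t$ over $x+B_R$. A jump changes the conditional expectation of $\eta^R(\cdot)$ by a vector with $\ell^1$ norm at most $2$ and supremum norm at most $R^{-d}$. Therefore
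\[
\sum_x\Var\eta^R(x)\le2R^{-d}\,\E\int_0^t\cA(\eta_s)\dx s\le CN^{d+1-2d/3}\le CN^{d-1/3}.
\]
By \eqref{shift}, $\sum_x\eta^R(x)(1-\eta^R(x))\le CR\,\cP(\eta_t)$. By concavity,
\[
\sum_xu_t(1-u_t)\le\sum_x\E\eta^R\,(1-\E\eta^R)=\sum_x\E[\eta^R(1-\eta^R)]+\sum_x\Var\eta^R .
\]

(b) The Doob martingale of $\sum_{\zeta>0}\eta_t$ has jumps bounded by $1$, and its predictable quadratic variation is at most $\int_0^t\cA(\eta_s)\dx s$. By Freedman's inequality \cite[Lemma 2.1]{vdG95}, the probability that such a martingale increases by $\lambda$ while its predictable quadratic variation is at most $V$ does not exceed $\exp(-\lambda^2/(2V+2\lambda))$. Take $\lambda=N^{d-1/9}$ and $V=CN^{d+1}$, and use \eqref{perim}.
\end{proof}

\begin{prop}\label{hard}
Let $H$ be compatible and $K$-Lipschitz, and let $\eta_0$ be the indicator of $\{x_d\le H(\hat x)\}$ or of $\{x_d<H(\hat x)\}$. Then for all $s,t\ge0$,
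\begin{equation}\label{holder}
\E\int_0^t\cP(\eta_s)\dx s\le CN^n(t+1),\qquad\|u_{t+s}-u_t\|_1\le CN^n\sqrt{s+1}.
\end{equation}
For $t\le KN^2$, the set $E_t=\{u_t\ge1/2\}$ satisfies $\|u_t-\1_{E_t}\|_1\le CN^{d-1/9}$. If $H$ is affine, then also $\|u_t-\eta_0\|_1\le CN^{d-1/9}$.
\end{prop}
\begin{proof}
Mollifying $H$ on a large constant scale yields a gauge with $|F-H|\le C$, so that $W(\eta_0)\le CN^n$. Proposition \ref{FK} gives the first bound in \eqref{holder}, and also $\E W(\eta_s)\le CN^n(s+1)$. For $a\ge1$ we have $\|\eta_s-\eta_0\|_1\le CN^na+W(\eta_s)/a$. By the Markov property and $\ell^1$ contraction, $\|u_{t+s}-u_t\|_1\le\E\|\eta_s-\eta_0\|_1$. The choice $a=\sqrt{s+1}$ gives the second bound.

There is a time $t'\in[t,t+N^{16/9}]$ with $\E\cP(\eta_{t'})\le CN^{d-7/9}$. Lemma \ref{conc}(a) at time $t'$ and \eqref{holder} give $\sum u_t(1-u_t)\le CN^{d-1/9}$. It remains to note that $|u_t-\1_{E_t}|\le2u_t(1-u_t)$.

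If $H$ is affine, monotonicity and translation invariance show that $u_t(x)$ is a nonincreasing function of $x_d-H(\hat x)$. So one of $E_t$ and $E_0$ contains the other. Since $\sum_x(u_t-\eta_0)=0$, we get $\|\1_{E_t}-\eta_0\|_1=|\sum_x(\1_{E_t}-u_t)|\le CN^{d-1/9}$.
\end{proof}

The next result turns such $\ell^1$ bounds into bounds on the highest particle.

\begin{prop}\label{clean}
Let the process be standard for $\zeta$, and let $[t_0,t_1]\subset[0,KN^2]$. Assume that $\sum_{\zeta>0}u_t\le KN^{d-1/9}$ for all $t\in[t_0,t_1]$. Then w.o.p.\ there is no particle in $\{\zeta>N^{1-\gamma}\}$
\begin{enumerate}
\item[(i)] during $[t_0,t_1]$, provided that $t_0=0$ and $\eta_0=0$ on $\{\zeta>0\}$;
\item[(ii)] during $[t_0+N^{2-\gamma},t_1]$, provided that $\sum_{\zeta>KN}u_t$ is negligible for $t\in[t_0,t_1]$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $k_0=2\max_{x,\,z\in S}|\nabla_z\zeta(x)|$, and define
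\[
M_t(a)=\sum_{\zeta(x)>a}u_t(x),\qquad U(a,s)=\int_s^{t_1}M_t(a)\dx t,\qquad B(a,s)=U(a-k_0,s)-U(a+k_0,s).
\]
In case (i) we always take $s=0$. For $k_0\le a\le N$ let $\Lambda=\{a<\zeta\le N^3\}$ and $\Pi=\sum_{x\in\Lambda^\circ}P_x$. By \eqref{speed}, everything that happens above $\zeta=N^3/2$ contributes negligibly.

\emph{Step 1: The perimeter in $\Lambda$.} We apply Lemma \ref{entropy} on $[s,t_1]$. The sum containing $u(x)-u(x+z)$ telescopes. Its time integral is at most $CB(a,s)+\ngl$ in absolute value, and so is that of $J_\Lambda$. A Bernoulli variable with mean $u$ has entropy at most $Lu+e^{-L}$. Hence $\Ent_\Lambda(t_1)\le LM_{t_1}(a)+\ngl$. Counting the jumps into $\{\zeta>a\}$ gives $M_{t_1}(a)\le M_s(a)+B(a,s)$. Thus
\begin{equation}\label{Dloc}
\int_s^{t_1}\sum_{x\in\Lambda^\circ}D_x\le CL\big(M_s(a)+B(a,s)\big)+\ngl .
\end{equation}
Let $V(t)=\sum_x(\zeta(x)-a)_+u_t(x)$ and $b(t)=M_t(a-k_0)-M_t(a+k_0)$. As in \eqref{PA}, telescoping gives $\Pi\le2\sum_{\Lambda^\circ}\alpha_x+Cb(t)+\ngl$. Therefore \eqref{down} implies
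\[
V'(t)\le-c\,\Pi+C\sum_{x\in\Lambda^\circ}D_x+Cb(t)+\ngl .
\]
We have $V(t_1)\ge0$, and in both cases $V(s)\le KNM_s(a)+\ngl$. Together with \eqref{Dloc} this gives
\begin{equation}\label{Ploc}
\int_s^{t_1}\Pi\le CNM_s(a)+CLB(a,s)+\ngl .
\end{equation}

\emph{Step 2: From perimeter to mass.} Choose an integer $R\le CN^{1-1/(9d)}$ with $R^d\ge2(K+1)N^{d-1/9}$. By Lemma \ref{conc}(b), for each $t$, w.o.p.\ there are at most $R^d/2$ particles in $\{\zeta>0\}$. On this event, every $x$ with $\zeta(x)>a+CR$ satisfies
\[
\eta_t(x)\le2R^{-d}\sum_{y\in B_R}|\eta_t(x)-\eta_t(x+y)| .
\]
We sum over those $x$ with $\zeta(x)\le N^3/2$, and decompose $y$ into steps as in \eqref{shift}. This yields $M_t(a+CR)\le CR\,\Pi+\ngl$. By \eqref{Ploc},
\[
U(a+CR,s)\le CRN\,M_s(a)+CRL\,B(a,s)+\ngl .
\]

\emph{Step 3: Iteration.} Put $\ell=RL^2$. Average the last inequality over $a\in[a_0+k_0,a_0+k_0+\ell]$ and, in case (ii), over $s\in[s_0,s_0+N\ell]$. In case (ii) we obtain
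\[
U(a_0+2\ell,s_0+N\ell)\le\frac CL\,U(a_0,s_0)+\ngl .
\]
In case (i) we have $M_0(a)=0$, and the same holds with both time arguments equal to $0$. Since $U(0,t_0)\le CN^{d+2}$, the result of $\lceil L\rceil$ iterations is negligible. Note that $\ell L=o(N^{1-\gamma})$.

Hence, with $a=N^{1-\gamma}-k_0$, there is a time $s$ at which both $M_s(a)$ and $U(a,s)$ are negligible; here $s=0$ in case (i), and $s\le t_0+N^{2-\gamma}$ in case (ii). The expected number of jumps out of sites in $\{\zeta>a\}$ during $[s,t_1]$ is at most $U(a,s)$. Unless such a jump occurs, no particle can enter $\{\zeta>N^{1-\gamma}\}$.
\end{proof}

\begin{cor}\label{confine}
Let $\zeta$ be an affine gauge.
\begin{enumerate}
\item[(a)] If $\eta_0=\1\{\zeta<0\}$, then w.o.p.\ $\eta_t=\eta_0$ outside $\{|\zeta|\le N^{1-\gamma}\}$ for all $t\le KN^2$.
\item[(b)] If the process is standard for $\zeta$, then w.o.p.\ $\eta_t=\eta_0$ outside $\{|\zeta|\le(K+1)N\}$ for all $t\le KN^2$. Moreover, for $\Lambda=\{|\zeta|\le(K+2)N\}$ and $t\le KN^2$,
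\begin{equation}\label{fisher}
\int_0^t\sum_{x\in\Lambda^\circ}D_x\le2|m_d|\ar\,t+CN^d .
\end{equation}
\end{enumerate}
\end{cor}
\begin{proof}
Part (a) follows from Propositions \ref{hard} and \ref{clean}(i), applied to particles and to holes. A standard process lies between two processes of the type in (a), which gives the first claim in (b). For the second use Lemma \ref{entropy}. By the first claim, \eqref{speed} and \eqref{telescope}, the term $J_\Lambda$ is negligible and the telescoping sum equals $m_d\ar+\ngl$. Finally $\Ent_\Lambda\le|\Lambda|\le CN^d$.
\end{proof}

\section{Planar shocks and the construction of the flux}\label{secflux}
On $\cC_N(\xi)$, with $w=w_N(\xi)$, run the real valued process $\theta_t$ from $\theta_0(x)=w\cdot\hat x-x_d$. Its level sets $\eta^k_t=\1\{\theta_t>k\}$, $k\in\R$, start as parallel planar shocks. A translation changes $\theta_0$ by a constant, so the law of $g_t=\theta_t-\theta_0$ is translation invariant. By Corollary \ref{confine}(a) and \eqref{speed}, for each $x$ and $t\le N^2$,
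\begin{equation}\label{gbound}
|g_t(x)|\le2N^{1-\gamma}\ \text{ w.o.p.},\qquad \E g_t(x)^2\le CN^4 .
\end{equation}
We define
\begin{equation}\label{PhiN}
\delta_z(t)=\E\big(\theta_t(0)-\theta_t(z)\big)_+,\qquad\Phi_N(\xi)=-\frac1{N^2}\int_0^{N^2}\sum_zp(z)\,\hat z\,\delta_z(t)\dx t .
\end{equation}
To relate this to the level sets, let $F_{z,t}(a)=\Pb(\theta_t(z)\le a<\theta_t(0))$, so that $\int F_{z,t}=\delta_z(t)$. For any weights $\omega_x\ge0$ and any $M>0$,
\begin{equation}\label{coarea}
\frac1M\int_0^M\sum_x\omega_x\,\E\chi_{x,x+z}(\eta^k_t)\dx k=\int F_{z,t}(a)\,\frac1M\sum_x\omega_x\1\{0\le a+\theta_0(x)\le M\}\dx a .
\end{equation}
For $\omega\equiv1$ and $M=N$ the right side is $\ar\,\delta_z(t)(1+O(1/N))$. Thus \eqref{perim} implies
\begin{equation}\label{dbound}
\int_0^{N^2}\sum_zp(z)\delta_z(t)\dx t\le CN^2,\qquad|\Phi_N(\xi)|\le C .
\end{equation}

We come to the comparison inequality. Fix a smooth $\varphi\ge0$ on $\R^n$ with $\int\varphi=1$, supported in the ball of radius $1/10$. Let $\eta$ be an exclusion process, with any initial law, on a cylinder of size $N\ge M$. Let $I$ be a time interval of length $M^2$ and let $y_0\in\R^n$. The window
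\[
\cW=\{x\in\Z^d:|\hat x-y_0|\le M/5,\ |x_d|\le M^3\}
\]
embeds, together with its neighbors, into every cylinder of size at least $M$. The local current and the local activity of $\eta$ are
\[
Q=\frac1{M^{d+1}}\int_I\sum_{x\in\cW,\,z}\varphi\Big(\frac{\hat x-y_0}M\Big)p(z)\hat z\,\E\chi_{x,x+z}(\eta_s)\dx s,\qquad
P=\frac1{M^{d+1}}\int_I\sum_{x\in\cW,\,z}p(z)\,\E\chi_{x,x+z}(\eta_s)\dx s .
\]
In our applications the cutoff $|x_d|\le M^3$ has a negligible effect, by \eqref{speed} or by inspection. In the next proposition, negligibility refers to $M$.

\begin{prop}\label{compare}
Let $|v|,|\xi|\le K$ and $M^{-\gamma/2}\le\eps\le K$. Put $\lambda_b(x)=b+v\cdot(\hat x-y_0)-x_d$. Assume that for each $s\in I$ there is a number $b_s\in[-M^2,M^2]$ such that, w.o.p.,
\[
\eta_s(x)=\1\{\lambda_{b_s}(x)>0\}\quad\text{for all }x\in\cW\text{ with }|\lambda_{b_s}(x)|>\eps M .
\]
Then, for large $M$,
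\[
(\xi-v)\cdot\big(\Phi_M(\xi)+Q\big)\ge-\eps\,(C_0P+C).
\]
\end{prop}
\begin{proof}
Shift time so that $I=[0,M^2]$. Run $\theta$ on $\cC_M(\xi)$, using the clocks of $\eta$ for the pairs $(x,z)$ with $x\in\cW$, and independent clocks otherwise. Let $w=w_M(\xi)$.

\emph{Step 1: The functional.} Let $\Psi$ be the convolution of $r\mapsto r_+$ with an even smooth probability density on $[-\eps M,\eps M]$, chosen so that $|\Psi''|\le C_0/(\eps M)$ and $|\Psi'''|\le C_0/(\eps M)^2$. Then $\Psi(r)\ge r_+$, with equality for $|r|\ge\eps M$. Put $\varphi_x=\varphi((\hat x-y_0)/M)\1\{|x_d|\le M^3/2\}$, and for $|b|\le2M^2$ let
\[
\ell(x)=\lambda_b(x)+g_s(x),\qquad e(x)=\Psi(\ell(x))-\eta_s(x)\ell(x)\ge0,\qquad\cE_b(s)=\E\sum_x\varphi_xe(x).
\]
Call the state at time $s$ \emph{good} if the event in the hypothesis occurs and $|g_s|\le2M^{1-\gamma}$ on $\cW$. By \eqref{gbound}, the other states contribute negligibly to all expectations below.

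Let $\cE(s)=\min_b\cE_b(s)$. Evaluating at $b_s$ gives $0\le\cE(s)\le C\eps^2M^{d+1}$. The function $b\mapsto\cE_b(s)$ is convex, with derivative $\E\sum_x\varphi_x(\Psi'(\ell(x))-\eta_s(x))$. At $b=b_s+4\eps M$ and in a good state, all terms of this sum are nonnegative, and they equal $\varphi_x$ where $-2\eps M\le\lambda_{b_s}(x)<-\eps M$. So the derivative is positive there. Likewise it is negative at $b_s-4\eps M$. Hence any minimizer $b$ lies within $4\eps M$ of $b_s$. The function $\cE$ is Lipschitz, and for a.e.\ $s$ its derivative equals $\partial_s\cE_b(s)$ at such a $b$. We fix $s$ and this $b$, and write $\lambda=\lambda_b$.

\emph{Step 2: The effect of one clock.} Suppose that the clock $(x,z)$ rings in a good state. Let $y=x+z$ and
\[
\chi=\chi_{x,y}(\eta_s),\qquad\delta=(\theta_s(x)-\theta_s(y))_+,\qquad\sigma_z=(w-v)\cdot\hat z,
\]
and denote the resulting changes by $\Delta$. If $|\lambda(x)|>6\eps M$, then $e(x)$ and $e(y)$ vanish before and after the move. So only $O(\eps M^d)$ sites $x$ matter, and for these we write
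\[
\Delta\sum\varphi\,e=\varphi_x\big(\Delta e(x)+\Delta e(y)\big)+(\varphi_y-\varphi_x)\Delta e(y).
\]
Since $e$ is $1$-Lipschitz in $\ell$ and $|\ell(y)|\le8\eps M$, the last term is at most $C_0(\delta/M+\eps\chi)$.

For the first term, note that $\ell=\theta_s-q$, where $q=\theta_0-\lambda$ is affine and $q(y)-q(x)=\sigma_z$. After the move, the pairs $(\eta(x),\eta(y))$ and $(\theta(x),\theta(y))$ are ordered in the same way. By the rearrangement inequality, $\eta(x)\theta(x)+\eta(y)\theta(y)$ has not decreased. Therefore
\[
-\Delta\big(\eta(x)\ell(x)+\eta(y)\ell(y)\big)\le\chi\,\sigma_z .
\]
If $\delta>0$ and $r=\ell(x)$, then the pair $(\ell(x),\ell(y))$ changes from $(r,r-\delta-\sigma_z)$ to $(r-\delta,r-\sigma_z)$. In all cases we get
\[
\Delta\big(\Psi(\ell(x))+\Psi(\ell(y))\big)=-\int_0^\delta\!\!\int_0^{\sigma_z}\Psi''(r-a-a')\dx a'\dx a
\le-\delta\sigma_z\Psi''(\lambda(x))+C\delta\,\frac{M^{1-\gamma}}{(\eps M)^2},
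\]
because $|r-\lambda(x)|+\delta+|\sigma_z|\le CM^{1-\gamma}$.

\emph{Step 3: Summation.} We have $\E\delta=\delta_z(s)$ for every $x$. Comparing a Riemann sum with its integral gives $\sum_x\varphi_x\Psi''(\lambda(x))=M^n(1+O(1/(\eps M)))$. Using $M^{-\gamma}\le\eps^2$, we find
\begin{align*}
\cE'(s)\le{}&\sum_{x,z}\varphi_xp(z)\sigma_z\E\chi_{x,x+z}-M^n\sum_zp(z)\sigma_z\delta_z(s)\\
&+C_0\eps\sum_{x\in\cW,\,z}p(z)\E\chi_{x,x+z}+C\eps M^n\sum_zp(z)\delta_z(s)+\ngl .
\end{align*}
Integrate over $I$, divide by $M^{d+1}$, and use \eqref{dbound}. The result is
\[
-C\eps^2\le(w-v)\cdot(Q+\Phi_M(\xi))+C_0\eps P+C\eps .
\]
Replacing $w$ by $\xi$ costs at most $C(1+P)/M\le\eps(1+P)$.
\end{proof}

Let $G(\xi)$ be the set of limit points of the bounded sequence $(\Phi_{2^k}(\xi))_{k}$, and define
\begin{equation}\label{defPhi}
\Phi(v)=\big\{a\in\R^n:(v-\xi)\cdot(a-a')\ge0\text{ for all }\xi\in\R^n,\ a'\in G(\xi)\big\}.
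\end{equation}

\begin{prop}\label{flux}
The map $\Phi$ is maximal monotone, contains $G$, and satisfies \eqref{growth}. Moreover, $a\in\Phi(v)$ as soon as
\begin{equation}\label{minty}
\text{for every $\xi$ there is $a'\in\Phi(\xi)$ with }(v-\xi)\cdot(a-a')\ge0 .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: $G$ is monotone.} Let $|\xi|,|\xi'|\le K$. Apply Proposition \ref{compare} to the level set $\eta^k$, $0\le k\le M$, of the planar process on $\cC_{2M}(\xi')$. We take $v=w_{2M}(\xi')$, $y_0=0$ and $\eps=M^{-\gamma/2}$. The hypothesis holds by Corollary \ref{confine}(a), and $P\le C$ by \eqref{perim}. Average over $k$ and over the four intervals of length $M^2$ which make up $[0,4M^2]$. By \eqref{coarea} with $\omega_x=\varphi(\hat x/M)$, the average of $Q$ is $-\Phi_{2M}(\xi')+O(1/M)$. Hence
\[
(\xi-\xi')\cdot\big(\Phi_M(\xi)-\Phi_{2M}(\xi')\big)\ge-CM^{-\gamma/2}.
\]
Now let $M_i=2^iM$ and $j\ge1$. For large $M$, independently of $j$, we can choose $0=t_0<\dots<t_j=1$ with $t_{i+1}-t_i\ge M_i^{-\gamma/4}$. Put $\xi_i=\xi+t_i(\xi'-\xi)$. Apply the last inequality to $\xi_i,\xi_{i+1}$ at scale $M_i$, divide by $t_{i+1}-t_i$, and sum over $i$. The sum telescopes to
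\[
(\xi-\xi')\cdot\big(\Phi_M(\xi)-\Phi_{2^jM}(\xi')\big)\ge-CM^{-\gamma/4}.
\]
Letting $j\to\infty$ and then $M\to\infty$ along suitable subsequences shows that $G$ is monotone. Thus $G\subset\Phi$.

\emph{Step 2: Maximality.} Let $a_i\in\Phi(v_i)$, $i=1,2$, and pick $a'\in G((v_1+v_2)/2)$. Then $(v_1-v_2)\cdot(a_1-a')\ge0$ and $(v_1-v_2)\cdot(a'-a_2)\ge0$. Adding these shows that $\Phi$ is monotone. By \eqref{defPhi} it has no proper monotone extension. If $(v,a)$ satisfies \eqref{minty}, the same midpoint argument shows that it is monotonically related to every point of the graph of $\Phi$. So $a\in\Phi(v)$.

\emph{Step 3: Growth.} Consider a level set $\eta^k$ on $\cC_N(\xi)$. Let $\bar D$, $\bar P$, $\bar\alpha$ and $J\in\R^d$ be the averages over $t\in[0,N^2]$, divided by $\ar$, of
\[
\sum_{x\in\Lambda^\circ}D_x,\qquad\E\cP,\qquad\E\cA,\qquad\sum_{x,z}p(z)z\,\E\chi_{x,x+z},
\]
with $\Lambda$ as in \eqref{fisher}. For large $N$ we have $\bar D\le3|m_d|$. Lemma \ref{static} and \eqref{telescope} then give
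\[
|J-m\bar\alpha|\le C_0\sqrt{\bar P},\qquad|z_d-w\cdot\hat z|\le C_0\sqrt{\bar P}\quad(z\in S).
\]
Here negligible errors were absorbed using $\bar P\ge|m_d|$. Since $\hat m=0$ and the vectors $\hat z$ span $\R^n$, it follows that $|\hat J|^2+|w|^2\le C_0\bar P$.

For the gauge $k-\theta_0$, the potential energy is nonnegative and vanishes at time $0$. Hence $J_d-w\cdot\hat J\ge0$, and by \eqref{PA},
\[
-w\cdot\hat J\ge-J_d\ge|m_d|\bar\alpha-C_0\sqrt{\bar P}\ge\tfrac14|m_d|\bar P-C_0 .
\]
Thus $|\hat J|^2+|w|^2\le C_0(1-w\cdot\hat J)$. This inequality is convex in $\hat J$, and by \eqref{coarea} the average of $-\hat J$ over $k\in[0,N]$ is $\Phi_N(\xi)+O(1/N)$. So $|a'|^2+|\xi|^2\le C_0(1+\xi\cdot a')$ for $a'\in G(\xi)$, which implies \eqref{growth} for $G$. For $a\in\Phi(\xi)$, the two bounds follow by comparing with $G(\xi+a/|a|)$ and with $G(\xi/2)$, respectively.
\end{proof}

\section{The limit for Lipschitz shocks}\label{seclip}
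\begin{prop}\label{lip}
Let $h_0$ be Lipschitz and $\eta_0(x)=\1\{x_d\le Nh_0(\hat x/N)\}$. Then \eqref{pde} has a solution $h$ which is continuous and Lipschitz in space, and the conclusions of Theorem \ref{main} and Theorem \ref{sharp}(b) hold.
\end{prop}
\begin{proof}
Fix $T$, and let $K$ bound $T$, $|h_0|$ and the Lipschitz constant of $h_0$. Solutions are unique, so it suffices to show that every subsequence has a further subsequence along which the claims hold.

\emph{Step 1: Compactness.} If $z\in\Z^d$ and $z_d\ge K|\hat z|$, then $\eta_0(x+z)\le\eta_0(x)$ for all $x$. By monotonicity and translation invariance, $u_t$ has the same property. View $E_t=\{u_t\ge1/2\}$ as a periodic subset of $\Z^d$, and let
\[
h_N(t,y)=\frac1N\sup\big\{x_d-K|\hat x-Ny|:x\in E_{N^2t}\big\}.
\]
This function is periodic and $K$-Lipschitz in $y$. The set $E_{N^2t}$ contains all sites strictly below the rescaled graph of $h_N(t,\cdot)$, and none strictly above it. Proposition \ref{hard} gives, for $s,t\le T$,
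\begin{equation}\label{hN}
\E\|\rho^N_t-\1_{h_N(t,\cdot)}\|_{L^1}\le CN^{-1/9},\qquad\|h_N(t,\cdot)-h_N(s,\cdot)\|_{L^1}\le C\sqrt{|t-s|}+CN^{-1/9}.
\end{equation}
By the Arzel\`a--Ascoli argument, along a subsequence $h_N$ converges uniformly to a continuous $h$, which is $K$-Lipschitz in space and satisfies $h(0,\cdot)=h_0$. This gives the $L^1$ convergence of $\rho^N_t$.

Given $\eps>0$, cover $[0,T]$ by finitely many overlapping intervals, on each of which $h+\eps/4\le f\le h+\eps/2$ for some smooth $f=f(y)$. For large $N$, the function $\zeta=x_d-Nf(\hat x/N)$ is a gauge (after enlarging $K$). By \eqref{hN} it satisfies the assumption of Proposition \ref{clean} on the corresponding time interval. Use case (i) on the first interval. Use case (ii) on the others, as Corollary \ref{confine}(b) and \eqref{speed} allow. Doing the same for holes proves the assertion of Theorem \ref{sharp}(b) along the subsequence.

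Define measures on $[0,T]\times\T^n$ by
\[
\pi_N=\frac1{N^n}\sum_{x,z}p(z)\,\E\chi_{x,x+z}(\eta_{N^2t})\dx t\otimes\delta_{\hat x/N},
\]
and let $j_N$ be the same expression with an additional factor $\hat z$. By \eqref{perim} they have bounded mass, so we may assume that $\pi_N\to\pi$ and $j_N\to j$ weakly. Applying the generator to $\sum_x\psi(\hat x/N)(\eta(x)-\1\{x_d\le0\})$, for smooth $\psi$, gives
\begin{equation}\label{cont}
\partial_th+\dv j=0
\end{equation}
in the sense of distributions on $(0,T)\times\T^n$. It remains to show that $j$ has a density and that $-j\in\Phi(\nabla h)$ a.e. The density is then bounded, by \eqref{growth}.

\emph{Step 2: The comparison inequality in the limit.} We may also assume that $2^{\lfloor\log_2N\rfloor}/N\to r_*$. Below, $r$ ranges over the numbers $r_*2^{-k}$, $k\geq1$. Let $Z_r\subset(0,T)\times\T^n$ be the product of $[t_0-r^2/2,t_0+r^2/2]$ with the closed ball $B(y_0,r/4)$. After excluding countably many $t_0$, the measure $\pi$ does not charge the end times of any $Z_r$.

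Suppose that at each time in $Z_r$, the oscillation of $h(t,y)-v\cdot y$ over $B(y_0,r/4)$ is at most $\eps r$. By Step 1, Proposition \ref{compare} applies with $M=2^{\lfloor\log_2N\rfloor-k}$ and with the window centered at $Ny_0$. Letting $N\to\infty$, we find for each $\xi$ some $a'\in G(\xi)$ with
\begin{equation}\label{macro}
(\xi-v)\cdot\Big(a'+\frac1{r^{d+1}}\int_{Z_r}\varphi\Big(\frac{y-y_0}r\Big)\dx j\Big)\ge-\eps\Big(C_0\frac{\pi(Z_r)}{r^{d+1}}+C'\Big).
\end{equation}
The constant $C'$ depends only on $p$ and on upper bounds for $|v|$, $|\xi|$ and $\eps$.

\emph{Step 3: $j$ is absolutely continuous.} We can always take $v=0$ and $\eps=K$. Take $\xi=Re$, with $|e|=1$ and $R>0$. Integrate \eqref{macro} over $(t_0,y_0)$ against a nonnegative continuous test function of compact support, and let $r\to0$. This gives the inequality of measures
\[
e\cdot j\ge-\frac{C_0K}R\,\pi-C_R\,\mathrm{Leb}\qquad\text{on }(0,T)\times\T^n .
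\]
Evaluate it on a Lebesgue null set and let $R\to\infty$. Since $e$ is arbitrary, $j$ vanishes on that set.

\emph{Step 4: Identification.} Almost every $(t_0,y_0)$ has the following properties. It is a Lebesgue point of $j$ with respect to parabolic cylinders, $\pi(Z_r)=O(r^{d+1})$ as $r\to0$, and $h(t_0,\cdot)$ is differentiable at $y_0$. Let $v=\nabla h(t_0,y_0)$ and
\[
h_r(s,y)=\frac{h(t_0+r^2s,y_0+ry)-h(t_0,y_0)}r .
\]
For $\psi\in C_c^\infty(\R^n)$, \eqref{cont} gives
\[
\int\psi\,\big(h_r(s,\cdot)-h_r(0,\cdot)\big)=\int_0^s\!\!\int\nabla\psi(y)\cdot j(t_0+r^2s',y_0+ry)\dx y\dx s' .
\]
The right side tends to $0$ uniformly in $|s|\le1/2$, because $\int\nabla\psi=0$. The functions $h_r(s,\cdot)$ are $K$-Lipschitz, so $h_r(s,y)\to v\cdot y$ locally uniformly in $y$ and uniformly in $|s|\le 1/2$.

Thus \eqref{macro} holds with $\eps\to0$ as $r\to0$. Since $G(\xi)$ is compact, we get for each $\xi$ some $a'\in G(\xi)$ with $(\xi-v)\cdot(a'+j(t_0,y_0))\ge0$. By \eqref{minty}, $-j(t_0,y_0)\in\Phi(v)$.
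\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{sharp} and \ref{facets}}\label{secend}
Theorem \ref{sharp} is contained in \eqref{holder} and Proposition \ref{lip}. For Theorem \ref{main}, we still have to show that a shock forms from arbitrary initial data.

\begin{proof}[Proof of Theorem \ref{main}]
The map $\Phi$ is the one from Proposition \ref{flux}.

\emph{Step 1: Bounded initial shocks.} Every solution satisfies the energy identity
\begin{equation}\label{energy}
\tfrac12\|h(t)\|_{L^2}^2+\int_s^t\!\!\int a\cdot\nabla h=\tfrac12\|h(s)\|_{L^2}^2 .
\end{equation}
Approximate a bounded $f$ in $L^2$ by Lipschitz functions, and let $(h^i,a^i)$ be the corresponding solutions. The $h^i$ converge in $C([0,T];L^2)$ to some $h$. By \eqref{energy} and \eqref{growth}, we may assume that $\nabla h^i\rightharpoonup\nabla h$ and $a^i\rightharpoonup a$ in $L^2$. Then $\partial_th=\dv a$, so $(h,a)$ also satisfies \eqref{energy}, and therefore $\iint a^i\cdot\nabla h^i\to\iint a\cdot\nabla h$. For a maximal monotone map, these convergences imply $a\in\Phi(\nabla h)$ a.e.\ \cite[Example 2.3.3 and Proposition 2.5]{Bre73}. So there is a solution starting from $f$, which we denote by $\mathsf S_tf$.

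By the same approximation, Proposition \ref{lip} and the $\ell^1$ contraction of the basic coupling, the following holds along any subsequence, for $t\ge\tau\ge0$:
\begin{equation}\label{restart}
\E\|\rho^N_\tau-\1_f\|_{L^1}\to0\quad\Longrightarrow\quad\E\|\rho^N_t-\1_{\mathsf S_{t-\tau}f}\|_{L^1}\to0 .
\end{equation}

\emph{Step 2: The density is $0$ or $1$.} Now consider the initial data of the theorem and fix $T$, which we may assume to be at most $K$. The process is standard for the gauge $x_d$. For $\psi\in C_c^\infty(\T^n\times\R)$, the functions $t\mapsto\int\psi\,\E\rho^N_t$ have uniformly bounded variation, up to an error $O(1/N)$, by \eqref{perim}. By Helly's theorem, along a subsequence $\E\rho^N_t$ converges weakly-$*$ to some $\rho_t$, for every $t\le T$. By Corollary \ref{confine}(b) and \eqref{speed}, $\rho_t$ equals $1$ below height $-K-1$ and $0$ above height $K+1$.

By \eqref{perim} and Fatou's lemma, for a.e.\ $t$ there is a further subsequence along which $\E\cP(\eta_{N^2t})=O(N^n)$. Along it, $\E\rho^N_t$ is precompact in $L^1_{\rm loc}$ by \eqref{shift}, and $\int\E\rho^N_t(1-\E\rho^N_t)\to0$ by Lemma \ref{conc}(a). Hence $\rho_t$ is an indicator function for a.e.\ $t$. For such $t$, weak convergence implies $\E\|\rho^N_t-\rho_t\|_{L^1}\to0$ along the whole first subsequence.

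\emph{Step 3: There are no overhangs.} Let $\psi\ge0$ be as above and $\psi_x=\psi(\hat x/N,x_d/N)$. Apply Lemma \ref{entropy} on $[N^2s,N^2t]$ to $\Lambda=\{x:\psi_x>k\}$, drop the terms $D_x$, and integrate over $k>0$. A jump crosses the boundary of $\Lambda$ for a set of $k$ of measure $O(1/N)$. By \eqref{perim} we obtain
\[
\int_{N^2s}^{N^2t}\sum_{x,z}p(z)\min(\psi_x,\psi_{x+z})\big(u(x)-u(x+z)\big)=\text{at most }O(LN^d).
\]
Replacing the minimum by $\psi_x$ costs $O(N^d)$, again by \eqref{perim}. Sum by parts, use $\hat m=0$, and divide by $N^{d+1}$. In the limit,
\[
m_d\int_s^t\!\!\int\rho\,\partial_{y_d}\psi\le0 .
\]
Since $m_d<0$, the function $\rho_t$ is nonincreasing in $y_d$ for a.e.\ $t$. So for a.e.\ $\tau$ we have $\rho_\tau=\1_{h(\tau)}$ for a function with $|h(\tau)|\le K+1$.

By \eqref{restart}, the function $h$ extends to all of $(0,T]$, it solves the equation on each $[\tau,T]$, and $\E\|\rho^N_t-\1_{h(t)}\|_{L^1}\to0$ for every $t\in(0,T]$. By \eqref{energy} and \eqref{growth}, both $\nabla h$ and $a$ are square integrable up to time $0$. Hence $h\in C([0,T];L^2)$.

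\emph{Step 4: The initial value.} Let $\psi\in C^\infty(\T^n)$ and $\psi_x=\psi(\hat x/N)$. Since $\hat m=0$, we have $\sum_zp(z)(\psi_{x+z}-\psi_x)=O(N^{-2})$. Lemma \ref{static}, with $\Lambda$ as in \eqref{fisher}, gives
\[
\Big|\frac{\mathrm d}{\mathrm ds}\sum_x\psi_x\big(u_s(x)-\eta_0(x)\big)\Big|\le\frac{C_\psi}{N^2}\,\E\cP(\eta_s)+\frac{C_\psi}N\Big(\E\cP(\eta_s)\sum_{x\in\Lambda^\circ}D_x\Big)^{1/2}+\ngl .
\]
Integrate over $[0,N^2\tau]$, use \eqref{perim} and \eqref{fisher}, and divide by $N^d$. By \eqref{init}, this gives $|\int\psi\,(h(\tau)-h_0)|\le C_\psi\sqrt\tau$. Thus $h(0)=h_0$. So every subsequential limit is the unique solution of \eqref{pde}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{facets}]
(a) Let $\varrho=p(-e_d)/p(e_d)>1$ and $\vartheta(s)=1/(1+\varrho^s)$. For $b\in[0,1]$, consider the product measure on $\cC_M$ with density $\vartheta(x_d-b)$. It is reversible for the vertical jumps. It is also invariant for the horizontal jumps, since the density is constant in each layer. So it is stationary; these measures appear in \cite{BL05}.

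The stationary process satisfies the hypothesis of Proposition \ref{compare} with $v=0$, $b_s=0$ and $\eps=M^{-\gamma/2}$, and $P\le C$. By detailed balance, the vertical jumps contribute $o(1)$ to $Q$. Hence
\[
Q\to m'f(b),\qquad f(b)=\sum_{k\in\Z}\vartheta(k-b)\big(1-\vartheta(k-b)\big).
\]
It follows that $\xi\cdot(a'+m'f(b))\ge0$ for all $\xi$ and all $a'\in G(\xi)$. By \eqref{defPhi}, $-m'f(b)\in\Phi(0)$. The function $f$ is the periodization of $\frac14\cosh^{-2}(\frac s2\log\varrho)$, whose Fourier transform has no real zeros. So $f$ is continuous and not constant, which proves (a).

(b) For $\xi$ in this set and large $N$, we have $\theta_0(x+z)>\theta_0(x)$ for all $x$ and all $z\in S$. The planar process is then frozen, and $G(\xi)=\{0\}$. Since the set is open, \eqref{defPhi} gives $\Phi(\xi)=\{0\}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{B Rdummy}\vspace{-\baselineskip}
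\end{thebibliography}
\vspace{-3em}
\renewcommand{\refname}{}
\begin{thebibliography}{99}
\bibitem{BL05} M. Bramson and T. M. Liggett, Exclusion processes in higher dimensions: stationary measures and convergence, \emph{Ann. Probab.} 33 (2005).
\bibitem{BM02} M. Bramson and T. Mountford, Stationary blocking measures for one-dimensional nonzero mean exclusion processes, \emph{Ann. Probab.} 30 (2002).
\bibitem{Bre73} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.
\bibitem{CM02} P. Caputo and F. Martinelli, Asymmetric diffusion and the energy gap above the 111 ground state of the quantum XXZ model, \emph{Comm. Math. Phys.} 226 (2002).
\bibitem{Fri90} J. Fritz, On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolau--Varadhan, \emph{Comm. Math. Phys.} 133 (1990).
\bibitem{FS97} T. Funaki and H. Spohn, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, \emph{Comm. Math. Phys.} 185 (1997).
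\bibitem{vdG95} S. van de Geer, Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes, \emph{Ann. Statist.} 23 (1995).
\bibitem{KS95} M. A. Katsoulakis and P. E. Souganidis, Generalized motion by mean curvature as a macroscopic limit of stochastic Ising models with long range interactions and Glauber dynamics, \emph{Comm. Math. Phys.} 169 (1995).
\bibitem{LST14} H. Lacoin, F. Simenhaus and F. L. Toninelli, Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow, \emph{J. Eur. Math. Soc.} 16 (2014).
\bibitem{LSV04} C. Landim, M. Sued and G. Valle, Hydrodynamic limit of asymmetric exclusion processes under diffusive scaling in $d\ge3$, \emph{Comm. Math. Phys.} 249 (2004).
\bibitem{LT18} B. Laslier and F. L. Toninelli, Lozenge tiling dynamics and convergence to the hydrodynamic equation, \emph{Comm. Math. Phys.} 358 (2018).
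\bibitem{Lig76} T. M. Liggett, Coupling the simple exclusion process, \emph{Ann. Probab.} 4 (1976).
\bibitem{Lig85} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.
\bibitem{MT97} F. Murat and L. Tartar, $H$-convergence, in \emph{Topics in the Mathematical Modelling of Composite Materials}, Birkh\"auser, 1997.
\bibitem{Nej21} P. Nejjar, $\mathrm{GUE}\times\mathrm{GUE}$ limit law at hard shocks in ASEP, \emph{Ann. Appl. Probab.} 31 (2021).
\bibitem{Rez91} F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\Z^d$, \emph{Comm. Math. Phys.} 140 (1991).
\bibitem{Spo93} H. Spohn, Interface motion in models with stochastic dynamics, \emph{J. Stat. Phys.} 71 (1993).
\end{thebibliography}

\end{document}
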